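\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbf C}
\newcommand{\pp}{\mathbf P}
\newcommand{\ii}{\mathrm i}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}

\title[The formal principle for curves]{The formal principle for compact curves with a general normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a compact Riemann surface of genus at least two, embedded with codimension at least two in a complex manifold. We prove Grauert's formal principle when all symmetric powers of the normal bundle are stable, as they are for a very general stable bundle of any degree. The new case is degree zero, where the normal bundle is unitary flat. There every formal isomorphism converges, with no small divisor condition and no assumption of formal linearizability. We also extend Ueda's classification to this setting: either $C$ is a leaf of a foliation with linear holonomy, or it has a basis of pseudoconcave neighborhoods.
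\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the holomorphic classification of germs $(M,C)$, where $C$ is a compact Riemann surface embedded in a complex manifold $M$ of dimension $d+1$. A \emph{formal isomorphism} from $(M,C)$ to $(M',C')$ is an isomorphism between the formal completions along the two curves. The germ $(M,C)$ satisfies Grauert's \emph{formal principle} if every germ formally isomorphic to it is biholomorphic to it.

The principle holds when the normal bundle $N$ of $C$ is negative \cite{Gr62,HR64} or positive \cite{CG81}. For unitary flat $N$ it can fail in two ways. The first is through small divisors, as Arnol'd discovered \cite{Ar76}. This happens even in rational surfaces \cite{FT26}. The second is a Stokes phenomenon, which affects neighborhoods that are not formally linearizable \cite{LTV}.

In higher codimension, Koike \cite{Ko20} and Gong--Stolovitch \cite{GS22} proved convergence theorems that address the first difficulty. They assume a small divisor condition, and they assume that the neighborhood is formally linearizable, at least in the vertical direction. If $C$ has genus at least two, all the obstruction groups $H^1(C,N\otimes S^mN^*)$ are nonzero, so the latter assumption imposes infinitely many conditions on $M$.

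Our main result is that, for a general flat normal bundle of rank at least two, neither kind of divergence occurs, whatever the neighborhood.

\begin{thm}\label{main}
Let $C$ be a compact Riemann surface of genus at least two, embedded with codimension $d\geq2$ in a complex manifold $M$. Suppose that $\deg N=0$ and that $S^mN$ is stable for every $m\geq1$. Then every formal isomorphism from $(M,C)$ to any germ $(M',C')$ converges.
\end{thm}

The hypothesis says that $N$ is unitary flat and that its monodromy group has dense orbits on the unit sphere (Lemma~\ref{trans}). In each rank and degree, the stability of all symmetric powers holds outside a countable union of proper subvarieties of the moduli space of stable bundles; see \cite[Thm.~I.10.5]{Ha70}. Together with the classical results, Theorem~\ref{main} therefore settles Grauert's problem for very general normal bundles.

\begin{cor}\label{alldeg}
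Let $C$ have genus at least two and codimension at least two in $M$. If all symmetric powers of $N$ are stable, then $(M,C)$ satisfies the formal principle.
\end{cor}

The proof rests on a geometric alternative. The Ueda type is recalled in section~\ref{sec:formal}.

\begin{thm}\label{alt}
Under the assumptions of Theorem~$\ref{main}$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] The germ is of infinite type, and $C$ is a leaf of a nonsingular holomorphic foliation of a neighborhood whose holonomy is linear and unitary.
\item[(b)] The germ is of finite type $k$. For each $\kappa>2k/(d+1)$ there is a smooth function $p\asymp\operatorname{dist}(\cdot,C)^{-\kappa}$ on a punctured neighborhood of $C$ whose Levi form has two positive eigenvalues. In particular, $C$ has a basis of pseudoconcave neighborhoods.
\end{enumerate}
\end{thm}

For $d=1$ these statements correspond to theorems of Ueda \cite{Ue82}, and (a) then requires an arithmetic condition. In higher codimension, (a) was obtained under small divisor conditions in \cite{Ko20,GS22}, and our proof of (a) stays close to known methods. The substance of this paper is the case of finite type. We know of no earlier convergence theorem for such neighborhoods in codimension $d\geq2$. For curves in surfaces see \cite{PT21,Og24}, and for submanifolds that move in families see \cite{Hi81,Hw19}. We do not treat smaller monodromy groups, for which Theorem~\ref{main} can fail (Example~\ref{sharp}), or submanifolds of higher dimension.

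By suspension we obtain a result in local dynamics. It is an analogue in several variables of the Cerveau--Moussu rigidity theorem for nonsolvable groups of germs of $(\cc,0)$ \cite{CM88}.

\begin{cor}\label{groups}
Let $d\geq2$, and let $f_1,\dots,f_n$ be germs of biholomorphisms of $(\cc^d,0)$ whose linear parts generate a subgroup of $U(d)$ with dense orbits on the unit sphere. If $h$ is a formal diffeomorphism such that every $hf_jh^{-1}$ converges, then $h$ converges.
\end{cor}

The paper is organized as follows. Section~\ref{sec:formal} sets up transition functions and obstructions. It also states that the small divisors are at worst logarithmic, which follows from Solovay--Kitaev type estimates \cite{Va13}. Section~\ref{sec:vert} proves Theorem~\ref{alt}(a). In section~\ref{sec:maj} we use Ueda's majorant method, with the Fischer norm as in \cite{GS22}. For type $k$ it shows only that a formal isomorphism is Gevrey of each order $s>1/k$. Such a series is realized by a smooth map $F$ with $|\db F|\lesssim\exp(-\operatorname{dist}^{-\kappa})$, for any given $\kappa<k$.

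Section~\ref{sec:concave} proves Theorem~\ref{alt}(b) by an averaging argument. The alternative between linearizability and a sign for a second order average has a precedent in the work of Dolgopyat--Krikorian on diffeomorphisms of spheres \cite{DK07}. The decisive point here is numerical: the two conditions
\[
\frac{2k}{d+1}<\kappa<k
\]
are compatible exactly when $d\geq2$. So $e^p$ can serve as a Carleman weight for the error $\db F$. In section~\ref{sec:newton} we remove this error by a Newton scheme in which the weight is $e^{Jp}$ and $J\to\infty$. The $L^2$ estimates are proved in the appendix.

The letter $A$ denotes positive constants that may change from line to line. We write $a\lesssim b$ for $a\leq Ab$, and $a\asymp b$ for $a\lesssim b\lesssim a$. We shrink $M$ around $C$ when needed.

\section{Transition functions and formal obstructions}\label{sec:formal}

\subsection{The monodromy}

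\begin{lemma}\label{trans}
Let $N$ have degree zero and rank $d\geq2$. All $S^mN$ are stable if and only if $N$ is unitary flat and the closure $G\subset U(d)$ of its monodromy group is transitive on the unit sphere.
\end{lemma}

\begin{proof}
The stable bundles of degree zero are the irreducible unitary flat ones \cite{NS65}. Hermitian forms on $S^m\cc^d$ correspond to real polynomials of bidegree $(m,m)$, and the invariant polynomials of this kind separate the $G$-orbits in $\pp^{d-1}$. Hence all $S^m\cc^d$ are irreducible if and only if $G$ is transitive on $\pp^{d-1}$. In that case an orbit in the sphere is either the whole sphere or a finite covering of $\pp^{d-1}$. The latter would give a section of the Hopf fibration, which is impossible.
\end{proof}

Until subsection~\ref{ss:end} we assume that $(M,C)$ is as in Theorem~\ref{main}.

\subsection{Transition functions}
Fix two finite coverings of $C$ by small geodesic discs $U_j^*\Subset U_j$, and a partition of unity $\{\chi_j\}$ subordinate to $\{U_j^*\}$. Extend the $\chi_j$ to $M$ by a smooth retraction $\pi\colon M\to C$. Choose holomorphic coordinates $\Phi_j=(z_j,v_j)\in\cc\times\cc^d$ near a slightly larger disc, such that $C=\{v_j=0\}$ and $dv_j$ is a flat unitary coframe of $N$. The transition functions $\Phi_{ij}=\Phi_i\Phi_j^{-1}$ have the form
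\begin{equation}\label{tf}
z_i=\varphi_{ij}(z_j)+\phi^h_{ij}(z_j,v_j),\qquad v_i=t_{ij}v_j+\phi^v_{ij}(z_j,v_j),
\end{equation}
with constant $t_{ij}\in U(d)$, $\phi^h_{ij}=O(|v_j|)$ and $\phi^v_{ij}=O(|v_j|^2)$. We do not assume that $TM|_C$ splits. Put $N_{ij}(z,v)=(\varphi_{ij}(z),t_{ij}v)$. The $t_{ij}$ define a unitary flat bundle $\tilde N$ on $M$. For a series $f$ in $v$, we write $[f]^m$ for its part of degree $m$ and $[f]^{\leq m}$ for its truncation.

A finite dimensional unitary representation $V$ of $U(d)$ defines a flat bundle $\mathcal V$ on $C$. For a holomorphic $0$-cochain $u$ with values in $\mathcal V$ or $TC\otimes\mathcal V$, put
\[
|u|=\max_j\sup_{U_j}|u_j|,\qquad |\delta u|=\max_{i,j}\sup_{U_j\cap U_i^*}|u_i-u_j|.
\]
The next result is proved in subsection~\ref{app1}.

\begin{prop}\label{cob}
There is a constant $A$, independent of $V$, with the following properties.
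\begin{enumerate}
\item[(a)] If $u$ has values in $\mathcal V$, there are constant vectors $x_j\in V$ with $\sup_{U_j}|u_j-x_j|\leq A|\delta u|$.
\item[(b)] Suppose moreover that $V$ is a space of polynomial maps $\cc^d\to\cc^d$ with terms of degrees $2,\dots,m$, with any invariant Hermitian norm. Then $|u|\leq K_m|\delta u|$, where $K_m=A(\log 2m)^A$.
\item[(c)] If $u$ has values in $TC\otimes\mathcal V$, then $|u|\leq A|\delta u|$.
\end{enumerate}
\end{prop}

\subsection{The Ueda type}\label{ss:type}
We recall the procedure of \cite{Ue82,Ko20}. If $\phi^v_{ij}=O(|v_j|^{k+1})$, then $\{[\phi_{ij}^v]^{k+1}\}$ is a cocycle with values in $N\otimes S^{k+1}N^*$. If it is a coboundary, we remove it by adding terms of degree $k+1$ to the $v_j$. Starting from $k=1$, we reach one of two situations.

\emph{Finite type $k$.} We have $\phi^v_{ij}=O(|v_j|^{k+1})$, and the class of the leading term in $H^1(C,N\otimes S^{k+1}N^*)$ is nonzero.

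\emph{Infinite type.} There are formal series
\begin{equation}\label{what}
\hat w_j=v_j+O(|v_j|^2)\quad\text{with}\quad \hat w_i\circ\Phi_{ij}=t_{ij}\hat w_j.
\end{equation}

Let $\hat F\colon(M,C)\to(M',C')$ be a formal isomorphism and let $\ell\geq1$. Local truncations of $\hat F$ at order $\ell$ are biholomorphisms near $\overline{U_j}$. We use them to transport the charts $\Phi_j$ to charts $\Phi_j'$ of $M'$. In these charts $\hat F$ is given by $I+f_j$, where
\begin{equation}\label{conj}
(I+f_i)\circ\Phi_{ij}=\Phi'_{ij}\circ(I+f_j),\qquad f_j=O(|v_j|^{\ell+1}),\qquad \Phi'_{ij}-\Phi_{ij}=O(|v_j|^{\ell+1}).
\end{equation}

\section{A Newton method for neighborhoods of infinite type}\label{sec:vert}

\begin{prop}\label{vert}
Any formal series $\hat w_j$ satisfying \eqref{what} converge.
\end{prop}

\begin{proof}
We change only the vertical coordinates. Let $B_\rho\subset\cc^d$ be the ball of radius $\rho\in[\frac12,1]$. Suppose that $\hat w_j=v_j+O(|v_j|^{m+1})$, so that $\phi^v_{ij}=O(|v_j|^{m+1})$, and that
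\[
|\phi^h_{ij}|\leq\e_*,\qquad|\phi^v_{ij}|\leq\e\qquad\text{on }(U_j\cap U_i^*)\times B_\rho .
\]
After a dilation of the $v_j$, this holds for $m=\rho=1$ with $\e_*$ and $\e$ as small as we wish.

Put $f_j=[\hat w_j-v_j]^{\leq2m}$. By \eqref{what},
\[
e_{ij}:=\phi^v_{ij}+f_i\circ\Phi_{ij}-t_{ij}f_j=O(|v_j|^{2m+1}).
\]
Dropping $\phi_{ij}^v$ from the argument of $f_i$ changes only terms of degree greater than $2m$. Therefore
\[
f_i\circ N_{ij}-t_{ij}f_j=-\Bigl[\phi^v_{ij}+\sum_{a\geq1}\frac{(\phi^h_{ij})^a}{a!}\,(\pd_z^af_i)\circ N_{ij}\Bigr]^{\leq2m}.
\]
We measure functions of $v$ in $L^2(\pd B_\rho)$, where truncation is an orthogonal projection. By Proposition~\ref{cob}(a) and the Cauchy estimates, $|\pd_z^af_i|\leq a!A^a|\delta f|$ on $U_i^*$ for $a\geq1$. Hence $|\delta f|\leq A\e+A\e_*|\delta f|$, and $|\delta f|\lesssim\e$ if $\e_*$ is small. Proposition~\ref{cob}(b) gives $|f|\lesssim K_{2m}\e$. Since $f_j$ has degree at most $2m$ in $v_j$,
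\[
\sup_{U_j\times B_\rho}|f_j|\leq Am^{d+1}\e .
\]

Let $\sigma=m^{-1/2}/100$. If $m^{d+2}\e$ is small enough, the map $v\mapsto v+f_j(z,v)$ has an inverse $G_j(z,\cdot)\colon B_{\rho-2\sigma}\to B_{\rho-\sigma}$. Take $v_j+f_j$ as new vertical coordinates. The new $\phi^h_{ij}$ is $\phi^h_{ij}(z,G_j)$, which is still bounded by $\e_*$. The new $\phi^v_{ij}$ is $e_{ij}(z,G_j)$. By the Schwarz lemma, our assumptions are reproduced with
\[
m'=2m,\qquad\rho'=\rho-3\sigma,\qquad \e'=Am^{d+1}e^{-\sqrt m/50}\,\e .
\]
If the initial $\e$ is small, then $m^{d+3}\e$ stays small at all steps, and $\rho$ stays above $\frac12$. The successive coordinates converge uniformly near $U_j$, and the limit has Taylor series $\hat w_j$.
\end{proof}

The equations $d\hat w_j=0$ define the foliation in Theorem~\ref{alt}(a).

\section{A majorant method for formal isomorphisms}\label{sec:maj}

\begin{prop}\label{gevrey}
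Let $f_j=(f_j^h,f_j^v)$ satisfy \eqref{conj}. Suppose that either
\begin{enumerate}
\item[(a)] $\phi^v_{ij}=O(|v_j|^{k+1})$ and $s>1/k$, or
\item[(b)] $\phi^v_{ij}=0$, $f^v_j=0$ and $s=0$.
\end{enumerate}
Then there is $\e>0$ such that $|[f_j]^m(z,v)|\leq(m!)^s(|v|/\e)^m$ for all $m$ and all $z\in U_j$.
\end{prop}

\begin{proof}
On homogeneous polynomials we use the modified Fischer norm $|\sum a_Qv^Q|^2=\sum|a_Q|^2Q!/|Q|!$. It is $U(d)$-invariant and submultiplicative \cite[\S3.2]{GS22}, and it dominates the sup norm on the unit ball. On polynomials of degree $m$, each $\pd/\pd v^\mu$ has norm at most $m$. Rewrite \eqref{conj} as
\begin{multline*}
f_i\circ N_{ij}-D\Phi'_{ij}(z,0)f_j=(\Phi'_{ij}-\Phi_{ij})\\
+\bigl(\Phi'_{ij}\circ(I+f_j)-\Phi'_{ij}-D\Phi'_{ij}(z,0)f_j\bigr)-\bigl(f_i\circ\Phi_{ij}-f_i\circ N_{ij}\bigr),
\end{multline*}
and call the three terms on the right $R_1,R_2,R_3$. Their parts of degree $m$ involve only $[f]^{\leq m-1}$. We estimate them on $U_j\cap U_i^*$. Apply Proposition~\ref{cob}(b) to the vertical component, and then Proposition~\ref{cob}(c) to the horizontal one. This gives
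\begin{equation}\label{rec}
|[f]^m|\lesssim K_m\bigl(|[R_1]^m|+|[R_2]^m|+|[R_3]^m|\bigr).
\end{equation}
In case (b) there is no vertical component. In that case we read $K_m=1$ and $1/k=0$.

Put $w_m=\e^m/(m!)^s$ and $X_n=\sum_{m\leq n}w_m|[f]^m|$. For $a,b\geq1$ we have
\begin{equation}\label{wts}
w_{a+b}\leq w_aw_b,\qquad K_{a+b}w_{a+b}\lesssim w_aw_b,\qquad w_{a+b}\leq w_a\e^ba^{-bs}.
\end{equation}
Assume that $X_{n-1}\leq\e$, and let $Y_\nu=\sum_{m\leq n}K_mw_m|[R_\nu]^m|$. Clearly $Y_1\lesssim\e^2$. The term $R_2$ is a convergent power series in $(v_j,f_j)$ of order at least two. So the first two inequalities in \eqref{wts} give $Y_2\lesssim\e^2$.

For $R_3$ we use Taylor's formula at $N_{ij}$ and the Cauchy estimates in $z_i$ on $U_i^*$. The contribution of $[f]^m$ to $[R_3]^{m+b}$, $b\geq1$, is at most $|[f]^m|$ times the coefficient of $x^b$ in
\[
\frac1{1-Ax}\exp\Bigl(\frac{Amx^k}{1-Ax}\Bigr).
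\]
The exponential is absent in case (b). The Cauchy estimate on a circle of radius comparable to $m^{-1/k}$ bounds this coefficient by $A^bm^{b/k}$. Hence
\[
Y_3\leq X_{n-1}\sup_m\sum_{b\geq1}K_{m+b}(A\e)^bm^{-b(s-1/k)}\lesssim\e^2 .
\]
By \eqref{rec}, $X_n\leq A\e^2\leq\e$ when $\e$ is small. The assertion follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$ for infinite type]
By Proposition~\ref{vert}, the series $\hat w_j$ on $M$ and $\hat w_j\circ\hat F^{-1}$ on $M'$ converge. Take them as vertical coordinates, and normalize as in \eqref{conj} with $\ell=1$. Then $\phi^v_{ij}=0$ and $f_j^v=0$, so Proposition~\ref{gevrey}(b) applies.
\end{proof}

\section{Pseudoconcavity of neighborhoods of finite type}\label{sec:concave}

In this section the type is $k<\infty$ and $\kappa>2k/(d+1)$. In each chart we put $r=|v_j|$.

\begin{prop}\label{weight}
Near $C$ there are a smooth function $p\asymp r^{-\kappa}$ and a Hermitian metric $\omega$ on $M\setminus C$ with the following properties, where norms and traces refer to $\omega$.
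\begin{enumerate}
\item[(a)] $|\pd p|\asymp r^kp$ and $|\pd\db p|\lesssim r^{2k}p$.
\item[(b)] The trace of $\ii\pd\db p$ on every complex hyperplane is at least $A^{-1}r^{2k}p$.
\item[(c)] $|d\omega|\lesssim r^k$, $|dz_j|\asymp1$ and $|dv_j|\lesssim r^{k+1}$.
\end{enumerate}
In the charts, the coefficients of $\omega$ and $\omega^{-1}$, and each of their derivatives, are bounded by powers of $1/r$.
\end{prop}

We often drop the index of the chart. In this section $O(r^a)$ denotes a function with a termwise differentiable asymptotic expansion whose terms are homogeneous in $v$ of degrees $a,a+1,\dots$. On $|v|=1$, each term is required to be a polynomial in $v,\bar v$ with coefficients smooth in $z$. This class is preserved by the changes of charts.

\subsection{The first approximation}
Represent the obstruction class by a harmonic form $\xi(z,v)\,d\bar z\neq0$. Here $\xi$ is a homogeneous polynomial vector field of degree $k+1$ in $v$, and its coefficients are antiholomorphic in $z$. With a suitable choice of sign, there are local primitives $g_j$, $\pd_{\bar z}g_j=\xi$, such that
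\[
v_i+g_i=t_{ij}(v_j+g_j)+O(r^{k+2}).
\]
Each $g_j$ is the sum of a holomorphic and an antiholomorphic function of $z_j$. We absorb the first into $v_j$, so that $\pd_zg_j=0$. The partition of unity gives a smooth section $\tilde v$ of $\tilde N$ with $\tilde v=v+g+O(r^{k+2})$ in each chart.

Let $p_0(v)=|v|^{-\kappa}$. We consider functions on $M\setminus C$ of the form
\begin{equation}\label{pform}
p=|\tilde v|^{-\kappa}+O(r^{k+1-\kappa})=p_0+2\operatorname{Re}(g\cdot\pd_vp_0)+O(r^{k+1-\kappa}).
\end{equation}
Subscripts $\mu,\bar\nu$ denote derivatives in $v^\mu,\bar v^\nu$, and repeated indices are summed. Let $Q$ be the Hermitian form $(p_0)_{\mu\bar\nu}$. If $\theta^\parallel,\theta^\perp$ are the components of $\theta\in\cc^d$ parallel and orthogonal to $v$, then
\begin{equation}\label{Q}
Q(\theta)=\frac{p_0}{r^2}\Bigl(\frac{\kappa^2}4|\theta^\parallel|^2-\frac\kappa2|\theta^\perp|^2\Bigr).
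\end{equation}
So the matrix $(p_{\mu\bar\nu})$ is invertible. We use the horizontal lift and geodesic curvature familiar from families of K\"ahler metrics \cite{Sc12}. Define $\eta$, $\theta$ and $c$ by
\begin{equation}\label{lift}
p_{z\bar\nu}+\eta^\mu p_{\mu\bar\nu}=0,\qquad\theta=dv-\eta\,dz,\qquad c=p_{z\bar z}+\eta^\mu p_{\mu\bar z}.
\end{equation}
Then
\begin{equation}\label{split}
\gamma:=\ii\pd\db p=c\;\ii\,dz\wedge d\bar z+p_{\mu\bar\nu}\,\ii\,\theta^\mu\wedge\bar\theta^\nu .
\end{equation}
Put $h=\xi\cdot\pd_vp_0$. By \eqref{pform}, $p_z=\bar h+O(r^{k+1-\kappa})$, and $\bar h$ is holomorphic in $z$. Hence
\[
c=O(r^{k+1-\kappa}),\qquad\eta=\eta_0+O(r^{k+2}),\qquad (p_0)_{\mu\bar\nu}\eta_0^\mu=-\overline{h_\nu}.
\]
Note also that $(p_0)_{\mu\bar\nu}\xi^\mu=h_{\bar\nu}$.

\subsection{An averaging formula}
Let $b=\langle\xi,v\rangle/|v|^2$, and let $\langle\cdot\rangle_S$ denote the mean over a sphere $|v|=r$.

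\begin{lemma}\label{mean}
We have $\langle Q(\xi)-Q(\eta_0)\rangle_S=\dfrac{k\kappa}2\Bigl(d+1-\dfrac{2k}\kappa\Bigr)\,p_0\,\langle|b|^2\rangle_S$.
\end{lemma}

\begin{proof}
The function to be averaged is $Q^{-1}(\db_vh)-Q^{-1}(\pd_vh)$, where $Q^{-1}$ is the dual form. Write $p_0=f(\log|v|^2)$, so that $f'=-\frac\kappa2p_0$, $f''=\frac{\kappa^2}4p_0$ and $h=f'b$. We have $b(\tau v)=\tau^kb(v)$ for $\tau\in\cc^*$.

The Euler field $Z=v\cdot\pd_v$ satisfies $Q(Z)=f''$, $Zh=(f''+kf')b$ and $\bar Zh=f''b$. The radial direction therefore contributes
\[
\frac{f''^2-(f''+kf')^2}{f''}|b|^2=-kf'\Bigl(2-\frac{2k}\kappa\Bigr)|b|^2 .
\]
Let $Z_2,\dots,Z_d$ be an orthogonal basis of $v^\perp$ with $|Z_a|=|v|$. Then $Q(Z_a)=f'$, and these directions contribute $-f'\sum(|Z_ab|^2-|\bar Z_ab|^2)$. Regard $b$ as a smooth section of $\mathcal O(k)$ on $\pp^{d-1}$. The Bochner--Kodaira identity for this bundle reads
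\[
\Bigl\langle\sum_a\bigl(|Z_ab|^2-|\bar Z_ab|^2\bigr)\Bigr\rangle_S=(d-1)k\langle|b|^2\rangle_S .
\]
Adding the two contributions gives the formula.
\end{proof}

Since $\pd_{\bar v}\langle\xi,v\rangle=\xi\neq0$, the function $b$ is not identically zero.

\begin{lemma}\label{cpos}
There is a function $p$ of the form \eqref{pform} with $c\asymp r^{2k-\kappa}$.
\end{lemma}

\begin{proof}
Suppose that $c=c_a+O(r^{a+1-\kappa})$, where $c_a$ is homogeneous of degree $a-\kappa$ and $k+1\leq a\leq2k$. Computing $\gamma^{d+1}$ from \eqref{split} in two charts shows that $c_a\,\ii\,dz\wedge d\bar z$ is a global form on $C$. It takes values in a unitary flat bundle of finite rank, whose fiber consists of homogeneous functions of $v$. By Lemma~\ref{trans}, the parallel sections of this bundle are the multiples of $r^{a-\kappa}$. Let $\omega_C$ be an area form of total mass one. Hodge theory gives a real section $q$ with
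\begin{equation}\label{corr}
c_a\,\ii\,dz\wedge d\bar z+\ii\pd_z\db_zq=I_a\,\omega_C,\qquad I_a:=\int_C\langle c_a\rangle_S\,\ii\,dz\wedge d\bar z .
\end{equation}
Adding $\sum\chi_jq(z_j,v_j)$ to $p$ preserves \eqref{pform}, and it replaces $c_a$ by $c_a+q_{z\bar z}$.

We compute $I_a$ by Stokes' theorem. The map $(\pi,\tilde v)$ identifies $M$ smoothly with a neighborhood of the zero section of $N$. With $\zeta=z\circ\pi$, we have
\[
z=\zeta+O(r),\qquad v=\tilde v-g(\zeta,\tilde v)+O(r^{k+2}).
\]
Let $X=\pd/\pd\zeta$ in the coordinates $(\zeta,\tilde v)$. Then $\theta(X)=-\eta_0+O(r^{k+2})$ and $\theta(\bar X)=-\xi+O(r^{k+2})$. By \eqref{split},
\[
-\ii\,\gamma(X,\bar X)=c_a+Q(\eta_0)-Q(\xi)+O(r^{a+1-\kappa}).
\]
On a compact hypersurface $|\tilde v|=\mathrm{const}$, the invariant volume forms of the spheres define a global closed form $\varsigma$ in the variable $\tilde v$, because $N$ is unitary flat. Since $\gamma$ is exact, $\int\gamma\wedge\varsigma=0$. The function $Q(\eta_0)-Q(\xi)$ is homogeneous of degree $2k-\kappa$. Letting the radius tend to zero, we obtain $I_a=0$ for $a<2k$, and
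\[
I_{2k}=\int_C\langle Q(\xi)-Q(\eta_0)\rangle_S\,\ii\,dz\wedge d\bar z .
\]
By Lemma~\ref{mean}, $I_{2k}$ is a positive multiple of $r^{2k-\kappa}$. It remains to apply \eqref{corr} for $a=k+1,\dots,2k$ in turn.
\end{proof}

\subsection{The metric}
\begin{proof}[Proof of Proposition~$\ref{weight}$]
Take $p$ from Lemma~\ref{cpos}. For a large constant $\lambda$, let $\omega_j$ be the fundamental form of the metric
\[
|dz|^2+r^{-2k-2}\bigl(|\theta^\parallel|^2+\lambda|\theta^\perp|^2\bigr)
\]
in the $j$th chart, and put $\omega=\sum\chi_j\omega_j$. We express forms in the coframe $(dz,r^{-k-1}\theta)$ and its conjugate. Since $\eta=O(r^{k+1})$, the form $dv$ has coefficients $O(r^{k+1})$.

Differentiating \eqref{lift} gives
\[
p_{\mu\bar\nu}\,(\pd_{\bar z}+\bar\eta\cdot\pd_{\bar v})\eta^\mu=-c_{\bar\nu}.
\]
Thus $(\pd_{\bar z}+\bar\eta\cdot\pd_{\bar v})\eta=O(r^{2k+1})$, and $d\theta=-d\eta\wedge dz$ has coefficients $O(r^{2k+1})$. So the exterior derivatives of the coframe have coefficients $O(r^k)$.

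Next we compare two charts. We have $p_{\mu\bar\nu}\theta^\mu=\pd(p_{\bar\nu})$, and these forms have size $r^{k-1-\kappa}$. The form $\pd(p_{\bar z})=p_{\mu\bar z}\theta^\mu+c\,dz$ has coefficients $O(r^{2k-\kappa})$. The chain rule and \eqref{tf} now show that $r^{-k-1}(\theta_i-t_{ij}\theta_j)$ has coefficients $O(r^k)$. It follows that in the $j$th chart
\[
\omega=\omega_j+(a_j-1)\,\ii\,dz\wedge d\bar z+O(r^k),
\]
where $a_j$ is positive, smooth across $C$ and independent of $\lambda$. This proves (c).

By \eqref{Q} and \eqref{split}, the eigenvalues of $\gamma/(r^{2k}p)$ are, up to errors tending to zero with $r$,
\[
\frac{c}{a_jr^{2k}p},\qquad\frac{\kappa^2}4,\qquad-\frac\kappa{2\lambda}\quad(d-1\text{ times}).
\]
The first two lie between positive constants independent of $\lambda$. For large $\lambda$, the sum of any $d$ eigenvalues is therefore bounded below by a positive constant. This gives (b) and the second estimate in (a). Finally, $\pd p=p_\mu\theta^\mu+O(r^{k-\kappa})\,dz$ gives the first estimate in (a).
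\end{proof}

This proves Theorem~\ref{alt}(b), the pseudoconcave neighborhoods being $C\cup\{p>t\}$. The two cases of the theorem exclude each other. Indeed, in case (a) the function $|\hat w_j|^2$ is plurisubharmonic and nonconstant, which the maximum principle forbids near the closure of a pseudoconcave neighborhood.

\section{A Newton method for neighborhoods of finite type}\label{sec:newton}

We now prove Theorem~\ref{main} for type $k<\infty$. Normalize $\hat F$ as in \eqref{conj} with $\ell=k+1$, and fix
\[
\kappa=k-\tfrac14,\qquad 1/s=k-\tfrac18 .
\]
Since $d\geq2$, we have $\kappa>2k/3\geq2k/(d+1)$. So Propositions~\ref{gevrey} and~\ref{weight} both apply. Put $\Omega_t=\{p>t\}\subset M\setminus C$ for large $t$. Closures of these sets are taken in $M\setminus C$.

\subsection{The nonlinear equation}
Let $T$ be the holomorphic line bundle on $M$ with transition functions $\det D\Phi_{ij}/\det t_{ij}=\pd z_i/\pd z_j+O(r^k)$. Then $T|_C=TC$. Put $E=T\oplus\tilde N$, and let $e_j$ be its natural trivializations. Choose a smooth metric on $T$ with negative curvature on $C$, and let $|\cdot|_0$ be the resulting norm on $E$. On $M\setminus C$ we use the rescaled norm
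\[
|u|^2=p^{-(k+1)/\kappa}|u^h|_0^2+|u^v|_0^2\asymp r^{k+1}|u^h|_0^2+|u^v|_0^2 .
\]
By Proposition~\ref{weight}(a) and (c), the curvature of $T$ for this norm satisfies
\begin{equation}\label{curv}
\ii\Theta_T\leq Ar^{k+1}\omega .
\end{equation}

For $x\in M$ and $x'\in M'$ close to the same point of $C\cong C'$, define
\[
\cL_i(x,x')=e_i(x)\bigl(\Phi'_i(x')-\Phi_i(x)\bigr)\in E_x,\qquad\cL=\sum\chi_i(x)\cL_i .
\]
Each $\cL_i$ is holomorphic. If $|\Phi_j'(x')-\Phi_j(x)|\lesssim r^{k+1}$, then in the $j$th chart
\begin{equation}\label{tri}
\pd_{x'}\cL_i=I+\begin{pmatrix}O(r^k)&O(1)\\O(r^{k+1})&O(r^k)\end{pmatrix}.
\end{equation}
The last matrix has size $O(r^{(k+1)/2})$ in the rescaled norm. By \eqref{tri}, the map $\cL(x,\cdot)$ has a local inverse $\cE(x,w)$. It is defined for $|w|_0$ less than a fixed constant, smooth in $x$ and holomorphic in $w$.

For a smooth section $w$ of $E$, the map $F(x)=\cE(x,w(x))$ satisfies
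\begin{equation}\label{P}
\db F=\cE_w\,\cP(w),\qquad\cP(w):=\db w+R(x,w),
\end{equation}
where
\[
R(x,w)=\cE_w^{-1}\db_x\cE=-\sum_i\cL_i(x,\cE(x,w))\,\db\chi_i .
\]
The linearization of $\cP$ at $w$ is $D=\db+R_w(x,w)$.

\begin{lemma}\label{bianchi}
Suppose that $|w|_0\leq r^{k+1}$. Then $|R_w|\lesssim r^{(k+1)/2}$, $D\cP(w)=0$, and $|D^2u|\leq p^A|\cP(w)||u|$ for every section $u$. If $|u|_0$ is small, then $|\cP(w+u)-\cP(w)-Du|\leq p^A|u|^2$.
\end{lemma}

\begin{proof}
By \eqref{conj}, $\cL(x,x')=O(r^{k+2})$ when $\Phi_j'(x')=\Phi_j(x)$. So \eqref{tri} applies at $x'=\cE(x,w)$. Since $\sum\db\chi_i=0$, the first estimate follows.

Differentiating $\db_x\cE=\cE_wR$ in $w$ gives $\db(\cE_wu)=\cE_wDu+\cE_{ww}(\cP(w),u)$ in a chart. Apply this to the form $\cP(w)$ in place of $u$. The left side is $\db\db F=0$, and the last term vanishes because $\cE_{ww}$ is symmetric. Hence $D\cP(w)=0$. Differentiating this identity with respect to $w$ gives $D^2u=-R_{ww}(u)\wedge\cP(w)$. The last assertion is Taylor's formula.
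\end{proof}

\begin{lemma}\label{w0}
There is a smooth section $w_0$ of $E$ such that $\cE(x,w_0)$ has asymptotic expansion $\hat F$ along $C$, $|w_0|_0\lesssim r^{k+2}$, and $|\cP(w_0)|=O(e^{-Jp})$ for every $J$.
\end{lemma}

\begin{proof}
Take $\e$ from Proposition~\ref{gevrey}(a), so that $|[f_j]^m|\leq(m^sr/\e)^m$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the $j$th charts put
\[
F_j=I+\sum_m\chi(16m^sr/\e)\,[f_j]^m=I+O(r^{k+2}).
\]
At a given point let $n$ be the largest integer with $16n^sr\leq\e$. Then $n\asymp r^{-1/s}$, $F_j=I+[f_j]^{\leq n}+O(2^{-n})$, and $\db F_j=O(2^{-n}/r)$.

On an overlap, the two maps $I+[f_i]^{\leq n}$ and $I+[f_j]^{\leq n}$, written in the same charts, are holomorphic and uniformly bounded for $|v|\leq\e n^{-s}/4$. They agree to order $n$ along $C$. By the Schwarz lemma, $F_i$ and $F_j$ differ by $O(2^{-n})$ at the given point. Since $1/s>\kappa$, the section $w_0=\sum\chi_j\cL(x,F_j(x))$ has the required properties.
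\end{proof}

\subsection{Weighted estimates}
For a function $\psi$ of $p$, put $\|u\|_\psi^2=\int_{\Omega_t}|u|^2e^{2\psi(p)}dV_\omega$, and let $D^*_\psi$ be the corresponding formal adjoint of $D$. For $J\geq1$ put
\begin{equation}\label{cJ}
\cJ=Jr^{2k}p\gtrsim r^{k+1/4}.
\end{equation}
The following estimates are proved in subsection~\ref{app2}.

\begin{prop}\label{carl}
Let $t$ be large, $J\geq1$ and $|w|_0\leq r^{k+1}$. Let $\psi$ be smooth and convex, with $\psi'\geq J/2$. With constants independent of $t,J,w$ and $\psi$, we have:
\begin{enumerate}
\item[(a)] $\|\cJ^{1/2}u\|_\psi\lesssim\|Du\|_\psi$ for all $u$ in the space $\mathcal C$ of smooth sections of $E$ on $\overline{\Omega_t}$ that vanish near $C$;
\item[(b)] $\|\cJ^{1/2}\beta\|_\psi\lesssim\|D\beta\|_\psi+\|D^*_\psi\beta\|_\psi$ for all smooth $E$-valued $(0,1)$-forms $\beta$ with compact support in $\Omega_t$.
\end{enumerate}
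\end{prop}

Estimate (b) does not include the boundary of $\Omega_t$, so it does not let us solve the linearized equation exactly. It does show that the residual of a least squares solution is concentrated near that boundary. We can then increase the weight at a small cost.

\subsection{The iteration step}
Put $L=Jt$. We say that a smooth section $w$ on $\overline{\Omega_t}$ is \emph{admissible} if $w=w_0$ near $C$ and $|w|_0\leq r^{k+1}$. Consider the condition
\begin{equation}\label{PJt}
|\cP(w)|\leq\exp\bigl(-L^{3/4}-J(p-t)\bigr)\quad\text{on }\Omega_t .
\end{equation}

\begin{prop}\label{step}
There is $t_0$ with the following property. Let $t\geq t_0$ and $J\geq1$, and let $w$ be admissible and satisfy \eqref{PJt}. Put $J'=\frac32J$ and $t'=t(1+2L^{-1/4})$. Then there is a smooth section $w'$ on $\overline{\Omega_{t'}}$ that equals $w$ near $C$, satisfies \eqref{PJt} for $(J',t')$, and has $|w'-w|_0\leq L^{-1}e^{-\sqrt p}$.
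\end{prop}

\begin{proof}
All constants below are independent of $t,J$ and $w$. Put $\alpha=\cP(w)$, $\e=\exp(-L^{3/4})$ and $y=J(p-t)$. Since $Jp=L+y$, any fixed power of $Jp$ is at most $\exp(\sqrt L+y/100)$ when $t_0$ is large. We use this to absorb powers of $J$, $p$ and $1/r$.

\emph{Step 1. Least squares solutions.}
Let $q(p)$ be a bounded, smooth, concave, nondecreasing function that equals $p-t$ on a long interval $[t,t_1]$. Put
\[
\psi_a=1.6\,y-a\,q(p),\qquad0\leq a\leq0.7J .
\]
These weights are convex, satisfy $\psi_a'\geq0.9J$ and $0.9y\leq\psi_a\leq1.6y$, and define equivalent norms. By Lemma~\ref{w0}, $\|\alpha\|_{\psi_0}<\infty$. By \eqref{PJt} and dominated convergence, we can take $t_1$ so large that
\[
\|\alpha\|_{\psi_{0.7J}}\leq\e_1:=e^{A\sqrt L}\e .
\]
Let $\beta_a$ be the element of least $\psi_a$-norm in the closure of $\alpha+D\mathcal C$. This closure does not depend on $a$. Put
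\[
m(a)=\|\beta_a\|^2_{\psi_a}+\e_1^2 .
\]
Then $m(0.7J)\leq2\e_1^2$. Apply Proposition~\ref{carl}(a) with the weights $\psi_0$ and $0.9y$, and pass to the limit. We get $\beta_a=\alpha+Du_a$, where
\begin{equation}\label{ua}
\|\cJ^{1/2}u_a\|_{\psi_0}<\infty,\qquad\|\cJ^{1/2}u_a\|^2_{0.9y}\lesssim m(a).
\end{equation}
By minimality and Lemma~\ref{bianchi},
\begin{equation}\label{sys}
Du_a=\beta_a-\alpha,\qquad D\beta_a=D^2u_a,\qquad D^*_{\psi_a}\beta_a=0\qquad\text{in }\Omega_t,
\end{equation}
where $D^2$ has order zero and size at most $p^A|\alpha|$. This is an overdetermined elliptic system of first order, so $u_a$ and $\beta_a$ are smooth.

\emph{Step 2. Concentration near the boundary.}
Put $x=(p-t)/t$, $g=x(1+x)^2$ and $r_t=t^{-1/\kappa}$. Then $r\asymp r_t(1+x)^{-1/\kappa}$ and $\cJ=Lr^{2k}(1+x)$. By Proposition~\ref{weight}(a), $|dg|^2\lesssim r^{2k}(1+x)^6$. Since $2k/\kappa<3$, we obtain
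\[
\cJ g^2\gtrsim Lr_t^{2k}x^2,\qquad|dg|^2\lesssim r_t^{2k}\quad(x\leq1),\qquad|dg|^2\lesssim L^{-1}\cJ g^2\quad(x\geq1).
\]
By \eqref{PJt} and \eqref{ua},
\[
\|gD\beta_a\|^2_{\psi_a}\leq e^{A\sqrt L}\e^2m(a)\leq r_t^{2k}m(a).
\]
Apply Proposition~\ref{carl}(b) to $g\beta_a$, and absorb the contribution of $dg$ on $\{x\geq1\}$. This gives $\|\cJ^{1/2}g\beta_a\|^2_{\psi_a}\lesssim r_t^{2k}m(a)$.

To justify this use of (b), first replace $g$ by $\chi(p/n')\min\{(g-1/n)_+,n\}$, which is Lipschitz with compact support. The gradient of $\chi(p/n')$ is bounded and is supported in $\{p\geq n'\}$. So we may let $n'\to\infty$, absorb, and then let $n\to\infty$.

We have shown that $\|x\beta_a\|_{\psi_a}^2\lesssim m(a)/L$. Since $0\leq q\leq tx$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{conc}
\|q^{1/2}\beta_a\|^2_{\psi_a}\lesssim tL^{-1/2}m(a).
\end{equation}

\emph{Step 3. Increasing the weight.}
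Since $q$ is bounded, $m$ is Lipschitz. Using $\beta_a$ as a competitor for the weight $\psi_{a-\tau}$, we find
\[
m(a-\tau)\leq m(a)+2\tau\|q^{1/2}\beta_a\|_{\psi_a}^2+O(\tau^2)\qquad(\tau\to0^+).
\]
By \eqref{conc}, $-m'\lesssim tL^{-1/2}m$ almost everywhere. Integrate over $[0,0.7J]$ and recall that $Jt=L$. This gives $m(0)\leq e^{A\sqrt L}\e^2$. Thus $u=u_0$ and $\beta=\beta_0$ satisfy
\[
\|\beta\|_{1.6y}+\|\cJ^{1/2}u\|_{0.9y}\leq e^{A\sqrt L}\e .
\]

\emph{Step 4. Pointwise estimates.}
Each point of $\overline{\Omega_{t'}}$ is the center of an $\omega$-ball of radius $(Jp)^{-A}$ contained in $\Omega_t$. If $A$ is large, $y$ varies by at most $1$ on this ball. After an affine rescaling to unit size, the system \eqref{sys} has almost constant principal part and bounded terms of order zero. Interior $W^{1,n}$ estimates with large $n$ bound $(u,\beta)$ at the center by its $L^2$ norm and the sup norm of $\alpha$ on the ball, with the loss of a power of $Jp$. Hence
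\[
|u|\leq e^{A\sqrt L}\e\,e^{-0.85y}.
\]
The same holds on a slightly larger domain. We then use only the last two equations in \eqref{sys}, whose source is bounded by $p^A|\alpha||u|$, and obtain
\[
|\beta|\leq e^{A\sqrt L}\e\,e^{-1.5y}\quad\text{on }\overline{\Omega_{t'}}.
\]
The first bound in \eqref{ua} and the decay of $\alpha$ near $C$ show in the same way that $|u|=o(e^{-1.5y})$ as $p\to\infty$.

Put $\vartheta=\chi(p/n)$ and $w'=w+\vartheta u$. By Lemma~\ref{bianchi},
\[
\cP(w')=\vartheta\beta+(1-\vartheta)\alpha+u\,\db\vartheta+O(p^A|u|^2).
\]
For large $n$, the second and third terms are at most $\e e^{-1.5y}$. Since $1.5y=3L^{3/4}+J'(p-t')$, we obtain
\[
|\cP(w')|\leq\exp\bigl(A\sqrt L-4L^{3/4}-J'(p-t')\bigr).
\]
As $J't'\leq2L$, this implies \eqref{PJt} for $(J',t')$. Finally, $\sqrt p\leq\sqrt L+(1+y)/2$, so the bound for $u$ gives $|w'-w|_0\leq L^{-1}e^{-\sqrt p}$.
\end{proof}

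\subsection{End of the proofs}\label{ss:end}

\begin{proof}[Proof of Theorem~$\ref{main}$ for finite type]
If $t_0$ is large, then on $\Omega_{t_0}$ we have $|\cP(w_0)|\leq e^{-2p}$ and $|w_0|_0+e^{-\sqrt p}\leq r^{k+1}$. So $w_0$ is admissible and satisfies \eqref{PJt} for $(1,t_0)$. Apply Proposition~\ref{step} repeatedly. We get $J_n=(3/2)^n$ and $L_n\geq(3/2)^nt_0$. Since $\sum L_n^{-1}\leq1$, all the sections $w_n$ are admissible. Since $\sum L_n^{-1/4}<\infty$, the numbers $t_n$ increase to a finite limit $t_\infty$.

The sections $w_n$ converge uniformly on $\Omega_{t_\infty}$ to a section $w$ with $|w-w_0|_0\leq e^{-\sqrt p}$, and $\cP(w_n)\to0$ uniformly. By \eqref{P}, the map $F=\cE(x,w)$ is holomorphic on $\Omega_{t_\infty}$. It extends continuously, hence holomorphically, across $C$. Since $e^{-\sqrt p}$ vanishes to infinite order on $C$, the Taylor series of $F$ along $C$ is $\hat F$.
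\end{proof}

\begin{proof}[Proof of Corollary~$\ref{alldeg}$]
A stable bundle has a projectively flat Hermitian metric \cite{NS65}. So $N$ is Griffiths negative if $\deg N<0$, and Griffiths positive if $\deg N>0$. The formal principle holds in the first case by \cite{Gr62,HR64}, and in the second by \cite{CG81}. If $\deg N=0$, apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{groups}$]
Take $C$ of genus $\max(n,2)$. Then $\pi_1(C)$ maps onto the free group on $n$ generators. Suspend the two representations defined by the $f_j$ and by the $hf_jh^{-1}$. This gives two germs $(M,C)$ and $(M',C)$, and $(z,v)\mapsto(z,h(v))$ is a formal isomorphism between them. It converges by Lemma~\ref{trans} and Theorem~\ref{main}.
\end{proof}

\subsection{Examples}

\begin{exmp}
Every finite type occurs for every $N$ as in Theorem~\ref{main}. By Riemann--Roch, $H^1(C,N\otimes S^{k+1}N^*)\neq0$. Cover $C$ by a disc and the complement of a smaller closed disc, and represent a nonzero class by a section $\phi$ on the annulus between them. Regluing the two pieces of $N$ by $v\mapsto v+\phi(z,v)$ gives a neighborhood of type $k$.
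\end{exmp}

\begin{exmp}\label{sharp}
Let $N$ be unitary flat, and suppose that some $S^mN^*$, $m\geq1$, contains a line bundle of degree zero. After twisting $N$ by a suitable flat line bundle, there is a nonzero section $P$ of $S^mN^*$. For any divergent series $a$ in one variable with $a(0)=1$, the map $v\mapsto a(P(v))v$ is a divergent formal automorphism of $(N,C)$.

If $d=2$ and $G$ is not transitive on $\pp^1$, then $G$ has a finite orbit in $\pp^1$, and such a line bundle exists. So for unitary flat bundles of rank two, the hypothesis of Theorem~\ref{main} is necessary and sufficient for its conclusion to hold for all flat twists of $N$.
\end{exmp}

\appendix
\section{$L^2$ estimates for the linearized equations}

\subsection{Bounds for the coboundary operator}\label{app1}
We use the following form of the Solovay--Kitaev estimate; see \cite{Va13}. Let $H$ be a compact connected semisimple Lie group, and let $\Sigma$ be a finite set generating a dense subgroup. There is $A$ such that
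\begin{equation}\label{SK}
|x|\leq A(\log 2m)^A\max_{\sigma\in\Sigma}|\sigma x-x|
\end{equation}
for every vector $x$ of a unitary representation of $H$ that has no nonzero fixed vector and whose highest weights have norm at most $m$.

\begin{proof}[Proof of Proposition~$\ref{cob}$]
The smooth section $U=\sum\chi_iu_i$ satisfies $|U-u_j|\leq|\delta u|$ on $U_j$ and $|\db U|\lesssim|\delta u|$.

In case (c), the Bochner identity for the hyperbolic metric gives $\|U\|_{L^2}\lesssim\|\db U\|_{L^2}$. So $u_j$ is bounded by $A|\delta u|$ in $L^2(U_j)$, and hence pointwise on $U_j^*$. The bound extends to $U_j$ because the sets $U_j\cap U_i^*$ cover it.

For a unitary flat bundle the Bochner identity reads $\|\nabla U\|_{L^2}^2=2\|\db U\|_{L^2}^2$. Let $x_j$ be the mean of $U$ on $U_j$. The Poincar\'e inequality bounds $u_j-x_j$ by $A|\delta u|$ in $L^2(U_j)$, and hence pointwise on $U_j^*$. On a nonempty set $U_j\cap U_i^*$, the function $u_j$ is thus within $A|\delta u|$ of the constant $t_{ji}x_i$. By the $L^2$ bound, this constant is within $A|\delta u|$ of $x_j$. This proves (a).

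For (b), let $G^0$ be the identity component of $G$, and let $H=[G^0,G^0]$. The group $G^0$ is transitive on the sphere, so its center consists of scalars, and $H$ is transitive on $\pp^{d-1}$. As in Lemma~\ref{trans}, every $S^l\cc^d$ is irreducible under $H$. Comparing dimensions, we see that $\operatorname{Hom}(S^l\cc^d,\cc^d)$ has no nonzero $H$-fixed vector for $l\geq2$.

The monodromy group meets $G^0$ in a dense subgroup. Taking commutators, we see that it also meets $H$ in a dense subgroup. Since $H$ is semisimple, this subgroup contains a finite set $\Sigma$ generating a dense subgroup. Lift $\Sigma$ to $\pi_1(C)$, and lift $U$ to an equivariant function on the universal cover. Take a fixed disc containing a fundamental domain and its translates by $\Sigma$, and let $x$ be the mean of $U$ on this disc. The Poincar\'e inequality there gives $\|U-x\|_{L^2}\lesssim|\delta u|$, and so $|\sigma x-x|\lesssim|\delta u|$ for $\sigma\in\Sigma$. By \eqref{SK}, $\|U\|_{L^2}\leq K_m|\delta u|$. We conclude as in case (c).
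\end{proof}

\subsection{Carleman estimates}\label{app2}

\begin{proof}[Proof of Proposition~$\ref{carl}$]
By \eqref{cJ}, terms of size $r^{k+1}$, and in particular of size $r^{2k}$, are absorbed by $\cJ$ when $t$ is large. Since $|D-\db|^2\lesssim r^{k+1}$ by Lemma~\ref{bianchi}, it suffices to treat $D=\db$. Put $\gamma=\ii\pd\db p$ and $\sigma=\ii\pd p\wedge\db p$.

(b) We use the Bochner--Kodaira--Nakano inequality for a Hermitian metric \cite[Ch.~VII]{De12}. For a compactly supported form with values in a Hermitian holomorphic bundle of curvature $\Theta$, it states that
\[
\tfrac32\bigl(\|\db\beta\|^2+\|\db^*\beta\|^2\bigr)\geq\langle[\ii\Theta,\Lambda]\beta,\beta\rangle-A\bigl\||d\omega|\,\beta\bigr\|^2,
\]
where $A$ depends only on the dimension. For a scalar curvature form, the eigenvalues of $[\ii\Theta,\Lambda]$ on $(0,1)$-forms are traces of $-\ii\Theta$ on hyperplanes. With the weight $e^{2\psi}$, the curvature of each summand of $E$ is scalar, and by \eqref{curv} it satisfies
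\[
-\ii\Theta\geq2\psi'\gamma+2\psi''\sigma-Ar^{k+1}\omega .
\]
Now (b) follows from Proposition~\ref{weight}(b) and (c).

(a) Put $\omega'=\omega^{d-1}/(d-1)!$ and $\Upsilon=\sigma\wedge\omega'$. The subscript $b$ will denote restriction to the hyperplane $\ker\pd p$. For a $(1,1)$-form $\tau$ we have $\tau\wedge\Upsilon=|\pd p|^2(\tr_b\tau)\,dV_\omega$. Moreover
\[
dp\wedge\Upsilon=0,\qquad d\Upsilon=-dp\wedge\gamma\wedge\omega'+\sigma\wedge d\omega'.
\]
Let $\nabla=\nabla'+\db$ be the Chern connection of $E$, without the weight, and let $\mu=\ii\langle\nabla u,u\rangle$. Let $g(p)\geq0$ be smooth and vanish near $p=t$. By Stokes' theorem,
\begin{equation}\label{stokes}
\int g\,d\mu\wedge\Upsilon=\int g\,\mu\wedge d\Upsilon .
\end{equation}
By \eqref{curv}, the left side is at most
\[
\int g|\pd p|^2\bigl(|\db_bu|^2-|\nabla'_bu|^2+Ar^{k+1}|u|^2\bigr)dV_\omega .
\]

On the right side, the factor $\sigma$ removes the normal components of $\mu$. Therefore
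\[
|\mu\wedge\sigma\wedge d\omega'|\lesssim r^k|\pd p|^2|u|\bigl(|\nabla_b'u|+|\db u|\bigr).
\]
In the remaining term we write $\mu=\ii\pd|u|^2+O(|u||\db u|)$. The error contributes at most $Agr^k|\pd p|^2|u||\db u|$ to the integrand. Integration by parts gives
\[
-\int g\,\ii\pd|u|^2\wedge\db p\wedge\gamma\wedge\omega'=\int|u|^2|\pd p|^2\bigl(g'\tr_b\gamma+g\,O(r^{2k})\bigr)dV_\omega,
\]
by Proposition~\ref{weight}(a) and (c). Insert these estimates in \eqref{stokes} and absorb $\nabla'_bu$. We obtain
\[
\int g'|\pd p|^2(\tr_b\gamma)|u|^2dV_\omega\lesssim\int g|\pd p|^2\bigl(|\db u|^2+r^{k+1}|u|^2\bigr)dV_\omega .
\]
Take $g=\vartheta(p)\,p^{2k/\kappa-2}e^{2\psi}$, where $\vartheta$ is a nondecreasing cutoff function vanishing near $t$. Then $g'\geq Jg$ and $g|\pd p|^2\asymp\vartheta e^{2\psi}$. Use Proposition~\ref{weight}(b), absorb the last term, and let $\vartheta$ increase to $1$ on $(t,\infty)$. This proves (a).
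\end{proof}

\end{document}
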